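\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{applemma}{Lemma}
\renewcommand{\theapplemma}{A.\arabic{applemma}}

\newcommand{\HHH}{{\mathbb H}}
\newcommand{\Chat}{\hat{\mathbb C}}
\newcommand{\G}{\Gamma}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\CC}{{\mathcal C}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\title{Limits of limit sets are H\"older curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Cannon-Thurston maps of all Kleinian surface groups of a given topological type, normalised at a point of definite injectivity radius, are uniformly $\alpha$-H\"older after reparametrisation, for every $\alpha<1/2$. Along any sequence with a non-elementary discrete geometric limit, the reparametrised maps subconverge uniformly to a Cannon-Thurston map for that limit, which may be infinitely generated. Connected limit sets of finitely generated Kleinian groups are also uniformly H\"older curves.
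\end{abstract}

\maketitle

\section{Introduction}

Thurston asked in \cite[Problem 14]{Th} whether the limit sets of isomorphic Kleinian groups can be parametrised by a fixed space, and how the parametrisations vary with the group. Mj \cite{Mj1,Mj2} proved that these parametrisations, the Cannon-Thurston or \emph{CT}-maps, exist. Their dependence on the group is more delicate. They converge uniformly along strongly convergent sequences \cite{MS1,MS2,Mj3}. When the algebraic and geometric limits differ, as in \cite{KT}, Mj and Series \cite{MS1} observed that uniform convergence is impossible. They showed in \cite{MS2} that even pointwise convergence can fail, and Mj and Ohshika \cite{MO} determined exactly when this happens for quasi-Fuchsian sequences.

These results compare the maps with the \emph{CT}-map of the algebraic limit. The limit sets, however, converge to the limit set of the \emph{geometric} limit $H$. This group can be infinitely generated, with infinitely many degenerate ends \cite{OS}, so the existence theorems do not apply to it. In this paper we show that the curves subconverge uniformly, once they are run at the right speed, to a \emph{CT}-map for $H$.

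Everything rests on one estimate, which holds over the whole deformation space. Let $\G$ be a torsion-free Fuchsian group of finite coarea, uniformising the interior of a compact surface $S$. A \emph{Kleinian surface group} is an isomorphism $\rho\colon\G\to G$ onto a Kleinian group which takes parabolics to parabolics. Accidental parabolics are allowed. We use the ball model with centre $O$, and call a point \emph{$\epsilon$-thick} if each non-trivial element of $G$ moves it by at least $\epsilon$. For an open arc $J\subset S^1=\Lambda_\G$ put
\[
\ell(J)=\min\{d(O,\rho(g)O) : g\in\G\setminus\{1\}\text{ has a fixed point in }J\}.
\]

\begin{introthm}\label{A}
Given $S$ and $\epsilon>0$ there is $C$ with the following property. If $\rho\colon\G\to G$ is a Kleinian surface group for which $O$ is $\epsilon$-thick, then its CT-map $\hat i\colon S^1\to\Lambda_G$ satisfies
\[
\diam \hat i(J)\le C e^{-\ell(J)/4}
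\]
for every open arc $J\subset S^1$.
\end{introthm}

\begin{introthm}\label{B}
In the same situation there is a homeomorphism $\phi$ of $S^1$ such that $\hat i\circ\phi$ is $\alpha$-H\"older for every $\alpha<1/2$, with a constant depending only on $S$, $\epsilon$ and $\alpha$.
\end{introthm}

\begin{introthm}\label{C}
Let $\rho_n\colon\G\to G_n$ be Kleinian surface groups with CT-maps $\hat i_n$, and suppose that $G_n$ converges geometrically to a non-elementary Kleinian group $H$. After passing to a subsequence, there are homeomorphisms $\phi_n$ of $S^1$, a faithful action $\theta$ of $H$ on $S^1$ by homeomorphisms, and an equivariant surjection $\hat i_H\colon S^1\to\Lambda_H$ such that:
\begin{enumerate}
\item $\hat i_n\circ\phi_n\to\hat i_H$ uniformly;
\item $\phi_n^{-1}g_n\phi_n\to\theta(h)$ uniformly whenever $g_n\in\G$ and $\rho_n(g_n)\to h$;
\item $\hat i_H$ is $\alpha$-H\"older for every $\alpha<1/2$.
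\end{enumerate}
In particular $\Lambda_H$ is locally connected.
\end{introthm}

\begin{introthm}\label{D}
Let $G$ be a non-elementary torsion-free Kleinian group with $k$ generators and connected limit set, for which $O$ is $\epsilon$-thick. For each $\alpha<1/2$, the set $\Lambda_G$ is the image of an $\alpha$-H\"older loop whose constant depends only on $k$, $\epsilon$ and $\alpha$.
\end{introthm}

The threshold $1/2$ cannot be raised, since the curves of doubly degenerate groups fill the sphere. We make no claim at $\alpha=1/2$. Theorem~\ref{C} does not assume algebraic convergence. It shows that the discontinuities found in \cite{MS1,MS2,MO} are carried entirely by the homeomorphisms $\phi_n$.

The conclusion of Theorem~\ref{D} passes to Hausdorff limits by the Arzel\`a-Ascoli theorem. If weakly type preserving discrete faithful representations of a geometrically finite group converge algebraically, and geometrically to $H$, then their limit sets converge to $\Lambda_H$ by a theorem of Evans (\cite{Ev}, see \cite[Theorem 1.1]{MS1}). So if those limit sets are connected, $\Lambda_H$ is again a H\"older curve.

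Uniform control was known under restrictions on the geometry or the topology. For closed surfaces and a lower bound on the injectivity radius of the whole manifold, Miyachi \cite{Miy} obtained moduli of continuity, following the existence theorems of \cite{CT,Min1}. McMullen \cite{McM} described the geodesics in all punctured torus manifolds. Calegari and Loukidou \cite{CL} prove compactness, modulo M\"obius maps, for a class of sphere-filling curves taking arcs to $K$-quasidiscs, and point out that unbounded geometry takes one outside every such class. The estimates in \cite{Mj1} allow arbitrary geometry, but depend on the group.

Like \cite{Mj1}, we rely on the bi-Lipschitz model theorem of Minsky \cite{Min2} and Brock, Canary and Minsky \cite{BCM}. We also borrow the ladder and its retraction from Mitra \cite{Mit}. In place of split geometry we use a criterion, Theorem~\ref{criterion}, which can be applied inductively over subsurfaces. It is related to McMullen's stability theorem for ambient quasi-geodesics \cite[Theorem 8.1]{McM}. We do not assume that \emph{CT}-maps exist, so we also obtain a short proof of Mj's existence theorem for surface groups. The passage from counting crossings to compactness of curves is familiar from Aizenman and Burchard \cite{AB}.

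Section~\ref{prelim} fixes conventions and Section~\ref{tight} proves the criterion. Section~\ref{model} states what we need from the model manifold. Theorems~\ref{A} to~\ref{D} are proved in Sections~\ref{ladders} to~\ref{connected} respectively. Three computations with tubes are deferred to the Appendix.

\section{Preliminaries}\label{prelim}

\subsection{Kleinian groups}
Our Kleinian groups are discrete and torsion free, but not necessarily finitely generated. Standard facts about them can be found in \cite{Mar}. Two non-trivial elements with a common fixed point commute. Geometric convergence means convergence as closed subsets of $PSL_2(\mathbb C)$.

A \emph{tube} is a closed horoball, or the closed neighbourhood of radius $R\ge0$ of a complete geodesic. The \emph{depth} of a point in a tube is its distance from the complement. Fix $\epsilon_0$ smaller than the Margulis constant, and call a point \emph{thick} if it is $\epsilon_0$-thick. The remaining points form the thin part, whose components are interiors of tubes. We write $t(x)$ for the distance from $x$ to the set of thick points.

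By Lemma~\ref{A1}, $t(x)$ is bounded in terms of $\epsilon$ when $x$ is $\epsilon$-thick. By comparing volumes, the number of elements moving a thick point at most $R$ is bounded in terms of $R$.

\subsection{Cannon-Thurston maps}
Let $g^+$ denote the attracting fixed point of $g$, or its only fixed point if $g$ is parabolic. The \emph{CT}-map of a Kleinian surface group is the continuous extension $\hat i\colon S^1\to\Lambda_G$ of the map $g^+\mapsto\rho(g)^+$. It is equivariant and surjective. It is constant on no arc, because every arc contains fixed points of non-commuting elements.

\subsection{Notation}
Hyperbolic distance is $d$, the ball $B(x;R)$ is closed, and $\diam$ is Euclidean diameter. For $E\subset\HHH^3\cup\Chat$, the \emph{visual diameter} $\diam_xE$ is the supremum of the angles at $x$ between points of $E$. We take it to be $\pi$ if $x\in E$. On $\Chat$, moving $x$ a distance $r$ changes visual diameters by a factor of at most $e^r$. A path of visual diameter at least $\delta$ can be cut into $n$ consecutive subpaths of visual diameter at least $\delta/n$.

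A constant is \emph{uniform} if it depends only on $S$. We write $X\prec Y$ if $X\le CY$ for a constant $C$ depending only on the data in the statement being proved.

\section{A criterion for tightness}\label{tight}

In this section $G$ is any Kleinian group, and no constant depends on $G$. For $0<\delta\le\pi$ put $\tau(\delta)=2\log(20/\delta)$. The first lemma says that a connected set can always be viewed from a thick point.

\begin{lemma}\label{zoom}
Suppose $t(x)\le t$. Let $E\subset\HHH^3\cup\Chat$ be connected and disjoint from $B(x;t+\tau(\delta))$, with $\diam_xE\ge\delta$. Then there is a thick point $x'$ with $d(x,x')=t+\tau(\delta)$ and $\diam_{x'}E\ge1$.
\end{lemma}

\begin{proof}
Project $E$ radially to the boundary of the ball. By Lemma~\ref{A2} the projection lies in no single component of the thin part. Being connected, it contains a thick point $x'$, the projection of some $y\in E$. Choose $y'\in E$ making an angle at least $\delta/3$ with $y$ at $x$. The distance $h$ from $x'$ to the ray from $x$ through $y'$ satisfies $\sinh h\ge\sinh\tau(\delta)\sin(\delta/3)>10$. So this ray subtends an angle less than $1$ at $x'$, and the angle at $x'$ between $y$ and $y'$ exceeds $\pi-1$.
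\end{proof}

\begin{definition}
A rectifiable path $\gamma$ in $\HHH^3$ is \emph{$K$-tight} if $d(x,\beta)\le K$ whenever $\beta$ is a subpath of $\gamma$, $x$ is thick and $\diam_x\beta\ge1$.
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item Geodesic segments are $\tau(1)$-tight.
\item If some non-trivial $g\in G$ moves every point of a rectifiable path at most $L$, then the path is $K$-tight with $K$ depending only on $L$.
\item If $\gamma$ is $K$-tight and $\diam_x\gamma\ge\delta$, then $d(x,\gamma)\le t(x)+\tau(\delta)+K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{A2} for a tube of radius zero. In (2), the points moved at most $L$ form a tube, in which thick points have bounded depth by Lemma~\ref{A1}. So Lemma~\ref{A2} applies again. Part (3) follows from Lemma~\ref{zoom}.
\end{proof}

Say that $y,y'$ are \emph{$(K,m)$-linked}, where $m\ge1$, if there are thick points $z_1,\dots,z_m$ such that consecutive terms of $y,z_1,\dots,z_m,y'$ are at distance at most $K$.

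\begin{theorem}\label{criterion}
Given $K\ge\tau(1/5)$ and $A\ge1$ there is $K'$ with the following property. Let $\gamma$ be a rectifiable path. Suppose that whenever $y_1,y_2,y_3$ occur in this order along $\gamma$ and are pairwise $(K,m)$-linked, either the subpath from $y_1$ to $y_2$ or the subpath from $y_2$ to $y_3$ is a concatenation of at most $Am$ paths which are $K$-tight. Then $\gamma$ is $K'$-tight.
\end{theorem}

\begin{proof}
A \emph{view} is a pair $(x,\beta)$ with $x$ thick, $\beta$ a subpath of $\gamma$ and $\diam_x\beta\ge1$. Its \emph{cost} is the least $m$, possibly infinite, for which there are thick points $x=z_1,\dots,z_m$ with $d(z_j,z_{j+1})\le K$ and $d(z_m,\beta)\le K$. Since $d(x,\beta)$ is at most $K$ times the cost, it suffices to bound costs in terms of $A$.

Suppose $(x,\beta)$ has cost $m\ge2$, so that $d(x,\beta)>K$. Cut $\beta$ into consecutive subpaths $\beta_1,\dots,\beta_5$ with $\diam_x\beta_j\ge1/5$. Lemma~\ref{zoom} gives views $(x_j,\beta_j)$ with $d(x,x_j)\le K$. Each of them has cost at least $m-1$.

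By iteration, if a view has cost at least $n+2$, its path contains $2^n$ non-overlapping subpaths which belong to views of cost at least $2$. None of these subpaths is $K$-tight, and each has length at least $1$. As $\gamma$ has finite length, the costs are bounded.

Take $(x,\beta)$ of maximal cost $D$, and assume $D\ge3$. The five views $(x_j,\beta_j)$ have cost $D-1$ or $D$. Hence there are points on $\beta_1$, $\beta_3$ and $\beta_5$ which are pairwise $(K,2D+1)$-linked through $x$. By hypothesis, $\beta_2$ or $\beta_4$ is a concatenation of at most $A(2D+1)$ paths which are $K$-tight. It also contains $2^{D-3}$ non-overlapping subpaths which are not $K$-tight. Each of these has a break point of the concatenation in its interior. Thus $2^{D-3}\le A(2D+1)$, which bounds $D$.
\end{proof}

\section{The model manifold}\label{model}

Until the proof of Theorem~\ref{A}, we fix a Kleinian surface group $\rho\colon\G\to G$ and assume that $S$ is not a pair of pants. The word `bounded' will always mean uniformly bounded.

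\subsection{Blocks and tubes}
An \emph{elementary move} changes one curve of a pants decomposition. The other curves cut off a one-holed torus or four-holed sphere containing it, and in this subsurface it is replaced by a curve meeting it once or twice respectively.

The following statement collects the properties of the extended model which we use. The sequence $(P_i)$ is a resolution of the hierarchy with repetitions deleted \cite[Section 5]{Min2}. The pieces and their metrics are constructed in \cite[Sections 3.4 and 8]{Min2}. The homeomorphism is given by the Bilipschitz Model Theorem of \cite{BCM}.

\begin{theorem}[\cite{Min2,BCM}]\label{BCM}
There is a piecewise Riemannian manifold $M\cong\operatorname{int}S\times\mathbb R$, and a uniformly bi-Lipschitz homeomorphism $M\to\HHH^3/G$ inducing $\rho$. The manifold $M$ is divided into blocks, model tubes and an exterior, as follows.
\begin{enumerate}
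\item There are pants decompositions $P_i$ of $S$, indexed by an interval of integers called \emph{levels}. The decomposition $P_{i+1}$ comes from $P_i$ by an elementary move in a subsurface $D_i$. The levels at which a given curve occurs form an interval. Hence so do the levels $I(Z)$ at which a given pair of pants $Z$ occurs.
\item Blocks meet along \emph{gluing surfaces}, one for each pair of pants $Z$ which occurs. These are level copies of $Z$, all isometric to a standard one. The two blocks meeting along $Z$ are the internal blocks of the moves which create and destroy $Z$. Where there is no such move, a boundary block takes its place.
\item The \emph{internal block} $B_i$ is $D_i\times[-1,1]$ with trenches removed along the two exchanged curves. Its gluing surfaces are the pants of $P_i$ and $P_{i+1}$ in $D_i$. Marked by the two curves, it is isometric to one of finitely many standard blocks.
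\item A \emph{boundary block} retracts, by a uniformly Lipschitz homotopy equivalence, onto a surface made of uniformly bi-Lipschitz copies of its gluing surfaces and of flat annuli of bounded circumference. Its gluing surfaces occur together at some level. The exterior has a $1$-Lipschitz retraction onto the outer boundaries of these blocks.
\item The model tubes are disjoint, with one for each curve of $\partial S$ or of some $P_i$. Each is isometric to the quotient of a tube in $\HHH^3$ by a cyclic group, whose generator represents the curve and moves the points of the tube a bounded distance.
\end{enumerate}
\end{theorem}

We use the homeomorphism to identify the universal cover of $M$ with $\HHH^3$.

\subsection{Hexagons}
A hyperbolic metric on $S$ is \emph{adapted} to level $i$ if the boundary is geodesic and the geodesics in the classes of $P_i\cup\partial S$ have length $1$. The twists are arbitrary. With such a metric the universal cover $\widetilde S$ is a convex subset of $\HHH^2$. Its ideal boundary maps onto $S^1$, by identifying the two ends of each lift of a component of $\partial S$.

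A \emph{line} is a lift of a curve of $\partial S$ or of some $P_i$. To a line $v$ correspond a generator $g_v$ of its stabiliser in $\G$ and a lifted model tube $T_v\subset\HHH^3$. A point of $S^1$ is \emph{generic} if it is not an endpoint of any line. We regard generic points also as ideal points of $\widetilde S$.

The lines of level $i$ cut $\widetilde S$ into \emph{lifted pants}. The seams, that is the shortest arcs between distinct boundary curves of a pair of pants, cut each lifted pants into right-angled \emph{hexagons}. Adjacency across seams makes these the vertices of a trivalent tree. A hexagon is determined by its three lines, and we use this to identify hexagons across metrics and levels. Each hexagon $\Delta$ has a \emph{position} $x_\Delta\in\HHH^3$, namely the centre of the corresponding hexagon in the lifted gluing surface. Positions are equivariant.

The endpoints of the three lines of $\Delta$ cut $S^1$ into the \emph{arcs of $\Delta$}. There is a \emph{side arc} behind each line not in $\partial\widetilde S$, and a \emph{seam arc} behind each seam. A geodesic whose endpoints are generic and lie in the same arc misses $\Delta$. If they lie in different seam arcs, it meets $\Delta$.

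For each block $B$ we fix two adapted metrics $\sigma_B,\sigma'_B$ and a map $q_B\colon B\to S$ homotopic to the projection. For $B=B_i$ the metrics are adapted to levels $i$ and $i+1$. There are only finitely many elementary moves up to homeomorphism of $S$. So we can take the two metrics to be uniformly bi-Lipschitz to each other, and $q_B$ to be uniformly Lipschitz and to lift to a uniform quasi-isometry onto the universal cover of $D_i$.

For a boundary block, let $q_B$ be the retraction followed by the collapse of each flat annulus to a circle. Define $\sigma_B=\sigma'_B$ by gluing hyperbolic pants along these circles, with arbitrary twists along the other curves of that level. Again $q_B$ is uniformly Lipschitz. In both cases we arrange that the lift of $q_B$ takes $x_\Delta$ to within bounded distance of $\Delta$, for each hexagon $\Delta$ of the lifted block.

A \emph{step} is a pair of hexagons of the same lifted block at $\sigma_B$-distance at most $1$. Here each hexagon is drawn in whichever of $\sigma_B,\sigma'_B$ is adapted to it. Let $d_*(\Delta,\Delta')$ be the least number of steps leading from $\Delta$ to $\Delta'$.

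\begin{prop}\label{steps}
There are a uniform constant $L$ and a uniform function $N(R)$ such that:
\begin{enumerate}
\item Adjacent hexagons have positions at most $L$ apart. If $v$ is a line of $\Delta$ then $d(x_\Delta,T_v)\le L$. The element $\rho(g_v)$ moves points of $T_v$ at most $L$.
\item Hexagons of one lifted internal block $B$ at $\sigma_B$-distance at most $R$ have positions at most $N(R)$ apart.
\item The distance $d_*$ is finite. One can assign a hexagon $\Delta(z)$ to each thick point $z$ so that, for thick $z$ and $z'$,
\begin{align*}
d(z,z')\le R&\implies d_*(\Delta(z),\Delta(z'))\le N(R),\\
d(z,x_\Delta)\le R&\implies d_*(\Delta(z),\Delta)\le N(R),\\
d(z,T_v)\le R&\implies d_*(\Delta(z),\Delta)\le N(R)\text{ for some $\Delta$ with line $v$}.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
Parts (1) and (2) follow from Theorem~\ref{BCM} and the choice of $q_B$.

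Let $X$ be the complement of the interiors of the $T_v$. For $z$ in a lifted block, let $\Delta(z)$ be a hexagon of that block nearest to the image of $z$ under the lift of $q_B$. If $z$ is on a gluing surface, both choices of block give a hexagon boundedly many steps from the one containing $z$. Extend the assignment to the exterior by its retraction.

Distinct gluing surfaces are a definite distance apart, and the $q_B$ are uniformly Lipschitz. So if $z,z'$ are joined in $X$ by a path of length $l$, then $d_*(\Delta(z),\Delta(z'))\prec l+1$. An annulus in which a block meets a model tube is parallel to a boundary curve of one of its gluing surfaces. So if $z\in\partial T_v$, then $\Delta(z)$ is boundedly many steps from a hexagon with line $v$.

Now apply Lemma~\ref{A1} in the model metric. By its first part, every thick point $z$ is a bounded distance from $X$, and we define $\Delta(z)$ using a nearest point of $X$. By its second part, points of $X$ at distance at most $R$ are joined in $X$ by a path of length bounded in terms of $R$: replace each excursion of a shortest path into a tube by a path on its boundary. This proves (3).
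\end{proof}

\section{Flow paths and ladders}\label{ladders}

\subsection{Centres of triples}
Fix distinct generic points $a,b,c$. A lifted pants $Y$ is \emph{central} if no line in $\partial Y$ separates $Y$ from two of them. This condition involves neither a metric nor a level.

For central $Y$, define $Y_a$ as follows. If $a$ lies behind a line of $\partial Y$, then $Y_a$ is the bi-infinite path formed by the hexagons of $Y$ along that line. Otherwise $a$ is an end of the tree of $Y$, and $Y_a=\{a\}$. Define $Y_b$ and $Y_c$ likewise. A hexagon of $Y$ is \emph{central} if it is the median, in the tree, of some $a'\in Y_a$, $b'\in Y_b$ and $c'\in Y_c$. A \emph{fan} is a sequence of successively adjacent hexagons which share a line.

\begin{lemma}\label{centre}
\begin{enumerate}
\item There is exactly one central lifted pants $Y_i$ at level $i$. If $Q\subset P_i\cap P_j$, then $Y_i$ and $Y_j$ lie in the same piece of $\widetilde S$ cut along the lifts of $Q$.
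\item In any metric adapted to level $i$, the incentre of the ideal triangle $abc$ is a bounded distance from a central hexagon of $Y_i$.
\item Two central hexagons of $Y_i$ are joined by at most three fans of central hexagons.
\item The points $a$ and $b$ lie in different arcs of any central hexagon.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $o$ be the incentre. It is within distance $1$ of each side of the triangle. For $Q\subset P_i$, the pieces of $\widetilde S$ cut along the lifts of $Q$ are the vertices of a tree. Direct each edge towards the side containing at least two of $a,b,c$. No vertex has two outgoing edges, so there is at most one sink. A line directed away from $o$ separates $o$ from a side of the triangle, and so passes within $1$ of $o$. There are finitely many such lines. Hence a sink exists, and it lies within $1$ of $o$. For $Q=P_i$ the sink is $Y_i$, and for smaller $Q$ it is the piece containing $Y_i$. This proves (1).

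Let $o'$ be the point of $Y_i$ nearest to $o$. The rays from $o'$ to $a,b,c$ make definite angles with one another. Let $a'\in Y_a$ be a hexagon where the first ray leaves $Y_i$, or $a$ itself if it never leaves. Define $b',c'$ in the same way. The geodesics joining any two of $a',b',c'$ pass a bounded distance from $o'$. Since $Y_i$ is convex and uniformly quasi-isometric to its tree, $o'$ is a bounded distance from the median. This proves (2).

Move $a'$ along $Y_a$, keeping $b',c'$ fixed. The median is the projection of $a'$ to the path $[b',c']$. It is either constant or moves through adjacent hexagons of $Y_a\cap[b',c']$. Moving $a',b',c'$ in turn proves (3).

For (4), $a$ and $b$ are not in one side arc because $Y_i$ is central. If they were in one seam arc, then $Y_a$ and $Y_b$ would both lie in the branch of the tree beyond that seam. The hexagon would then not lie on $[a',b']$.
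\end{proof}

Suppose $Y_l\ne Y_{l+1}$. By (1), both lie in the same lift of $D_l$. The incentres for $\sigma_{B_l}$ and $\sigma'_{B_l}$ are a bounded distance apart. So by (2) and Proposition~\ref{steps}(2), there are central hexagons of $Y_l$ and $Y_{l+1}$ whose positions are within a uniform distance $L_1\ge L$.

A \emph{flow path from level $i$ to level $j\ge i$} is the piecewise geodesic through the positions of a finite sequence of central hexagons of the following kind. The sequence visits the distinct pants among $Y_i,\dots,Y_j$ in order. It consists of at most three fans in each, and moves at most $L_1$ in $\HHH^3$ from each to the next. We have shown that the positions of any two central hexagons are joined by a flow path.

\begin{prop}\label{flow}
Flow paths are uniformly tight.
\end{prop}

\begin{proof}
Consider a flow path from level $i$ to level $j$. The curves of $P_i\cap P_j$ belong to $P_l$ for all $l\in[i,j]$. Let $W$ be the component of $S$ cut along these curves which contains the images of $Y_i,\dots,Y_j$. We induct on the number $k$ of curves of $P_i$ in the interior of $W$.

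If $k=0$ then all the $Y_l$ coincide, and the path consists of at most three fans. A fan along $v$ stays a bounded distance from $T_v$, so it is uniformly tight by Lemma~\ref{basic}(2). Theorem~\ref{criterion} applies with $A=3$.

Let $k\ge1$, and let $K\ge\tau(1/5)$ serve for all smaller values. Call a subinterval of $[i,j]$ \emph{reducible} if some curve in the interior of $W$ belongs to $P_l$ throughout it. A flow path over a reducible interval is $K$-tight by induction. So a flow path over an interval covered by $n$ reducible intervals is a concatenation of at most $2n$ paths which are $K$-tight, counting the segments between them. Note that $I(Z)\cap[i,j]$ is reducible for every pair of pants $Z\subset W$ occurring in $[i,j]$, because $Z$ has a boundary curve in the interior of $W$.

Take three points in order along the path which are pairwise $(K,m)$-linked. Replace each by the hexagon at the start of its segment. We obtain central hexagons $\Delta_1,\Delta_2,\Delta_3$, at levels $i_1\le i_2\le i_3$ in $[i,j]$. By Proposition~\ref{steps}(3), $n=d_*(\Delta_2,\Delta_1)\prec m$. We claim that $[i_1,i_2]$ or $[i_2,i_3]$ is covered by $n+1$ reducible intervals. Given this, Theorem~\ref{criterion} completes the induction.

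Follow $n$ steps from $\Delta_2$ to $\Delta_1$, and let $Z_0,\dots,Z_n\subset S$ be the pants covered by the hexagons met. Let $q$ be the first index for which $I(Z_q)$ contains one of $i_1$, $i$ or $j$. We show by induction on $r\le q$ that $Z_r\subset W$, that $I(Z_r)$ meets $[i,j]$, and that $I(Z_0)\cup\dots\cup I(Z_r)$ is an interval.

This is clear for $r=0$. If it holds for some $r<q$, then $I(Z_r)$ lies strictly between $i$ and $j$. So both blocks meeting along $Z_r$ are internal blocks $B_l$ with $i\le l<j$, and for these $D_l\subset W$. Now $Z_{r+1}$ is a gluing surface of one of them. Hence $Z_{r+1}\subset W$, and each of $I(Z_r)$ and $I(Z_{r+1})$ contains $l$ or $l+1$. This is the statement for $r+1$.

Thus $q+1$ reducible intervals cover an interval containing $i_2$ and one of $i_1$, $i$, $j$. The claim follows.
\end{proof}

\subsection{Ladders}
Now fix only two distinct generic points $a,b$. A \emph{crossing line} is a line separating $a$ from $b$. A \emph{ladder hexagon} is one for which $a$ and $b$ lie in different arcs. Every hexagon with a crossing line is a ladder hexagon. By Lemma~\ref{centre}(4), so is every central hexagon of a triple $(a,b,c)$.

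The \emph{ladder} $\LL=\LL(a,b)\subset\HHH^3$ is the closed $R_0$-neighbourhood of the union of the positions of the ladder hexagons and the tubes $T_v$ of the crossing lines. Here $R_0\ge L_1$ is a uniform constant which will be fixed in the next proof.

\begin{prop}\label{ladder}
Any two points of $\LL$ are joined in $\LL$ by a uniformly tight path.
\end{prop}

\begin{proof}
Choose a uniform $K\ge\tau(1/5)$ so that geodesic segments, flow paths and rectifiable paths in any $T_v$ are $K$-tight. For $y,y'\in\LL$, let $n(y,y')$ be the least number of $K$-tight paths in $\LL$ whose concatenation joins $y$ to $y'$.

\smallskip\noindent\emph{Step 1. Let $\Delta,\Delta'$ be ladder hexagons of one level, at distance at most $R$ in a metric adapted to that level. If $R_0$ is large enough in terms of $R$, then $n(x_\Delta,x_{\Delta'})$ is bounded in terms of $R$.}

Any line $v$ of that level which separates $\Delta$ from $\Delta'$ is a crossing line. Otherwise $a$ and $b$ would both lie behind $v$ as seen from one of the two hexagons, and so in a single arc of that hexagon. A geodesic from $\Delta$ to $\Delta'$ passes through boundedly many hexagons. Join the positions of consecutive ones by a segment if they are adjacent, and by way of $T_v$ if a line $v$ separates them. Each hexagon met is boundedly many adjacencies from a ladder hexagon. So the resulting path lies in $\LL$ when $R_0$ is large.

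Steps 2 and 3 use this only for a uniform $R$ which is independent of $R_0$. That fixes $R_0$.

\smallskip
We now define the retraction. For any hexagon $\Delta$, choose a seam arc containing neither $a$ nor $b$. In it choose a generic end $c(\Delta)$ of the lifted pants of $\Delta$, at a definite angle from the endpoints of the arc as seen from the centre of $\Delta$. All lifted pants are isometric, so this angle is uniform and the same in every metric adapted to a level of $\Delta$.

In such a metric the geodesics from $c(\Delta)$ to $a$ and to $b$ pass a bounded distance from $\Delta$. It follows that the nearest point $\pi(\Delta)$ to $\Delta$ on the geodesic $ab$ is close to all three sides of the triangle $(a,b,c(\Delta))$. So $\pi(\Delta)$ is a bounded distance from the incentre.

Let $r(\Delta)$ be the position of a central hexagon of $(a,b,c(\Delta))$, at any level. Any two choices are joined by a flow path in $\LL$, so the choice affects $n$ by at most $1$.

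\smallskip\noindent\emph{Step 2. If $\Delta,\Delta'$ form a step, then $n(r(\Delta),r(\Delta'))$ is bounded.}

Let $\sigma$ and $\sigma'$ be the metrics of the block in which $\Delta$ and $\Delta'$ are drawn. The $\sigma'$-geodesics from $c(\Delta')$ to $a$ and $b$ pass a bounded distance from $\Delta'$. Since the metrics are uniformly bi-Lipschitz, the corresponding $\sigma$-geodesics pass a bounded distance from $\Delta$. So the $\sigma$-incentres of both triples are a bounded distance from $\pi(\Delta)$. Apply Lemma~\ref{centre}(2) and Step 1.

\smallskip\noindent\emph{Step 3. If $\Delta$ is a ladder hexagon, then $n(x_\Delta,r(\Delta))$ is bounded.}

Use any metric adapted to a level of $\Delta$. If $a$ and $b$ lie in different seam arcs, then $ab$ meets $\Delta$, and we conclude by Lemma~\ref{centre}(2) and Step 1. Otherwise $\Delta$ has a crossing line $v$. The projection of $v$ to the geodesic $ab$, which it crosses, stays a bounded distance from $v$. So $\pi(\Delta)$ is a bounded distance from a hexagon $\Delta''$ of the same level with line $v$. Join $x_\Delta$ to $x_{\Delta''}$ by way of $T_v$, and conclude as before.

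\smallskip\noindent\emph{Step 4. Conclusion.}

A point within $R_0$ of $T_v$, for a crossing line $v$, is joined by three $K$-tight paths in $\LL$ to the position of any hexagon with line $v$. So Steps 2 and 3 and the finiteness of $d_*$ show that $n$ is finite on $\LL$.

Suppose $y,y'\in\LL$ are $(K,m)$-linked through $z_1,\dots,z_m$. By Proposition~\ref{steps}(3), $\Delta(z_1)$ is boundedly many steps from a ladder hexagon $\Delta$ with $n(y,x_\Delta)\le3$. Choose $\Delta'$ in the same way for $z_m$ and $y'$. Then $d_*(\Delta,\Delta')\prec m$, so Steps 2 and 3 give $n(y,y')\prec m$.

Finally, join two given points of $\LL$ by a concatenation with the least possible number of $K$-tight pieces. By minimality, its subpath between any $y$ and $y'$ has at most $n(y,y')+2$ pieces. Theorem~\ref{criterion} now applies.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Let $F\subset S^1$ be the set of generic points which are fixed by non-trivial elements of $\G$. It is invariant, and contains the endpoints of the lifts of any primitive non-simple closed geodesic. So it is dense. Define $\hat i(g^+)=\rho(g)^+$ on $F$.

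Let $a,b\in F$ be distinct, with $a=g^+$. We first check that $\LL(a,b)$ accumulates at $\hat i(a)$. Take a hexagon $\Delta$ met by the axis of $g$. The two fixed points of $g$ are generic and lie in different arcs of $\Delta$. For large $n$, the point $g^{-n}b$ lies in the same arc as the repelling one. So $g^n\Delta$ is a ladder hexagon, and its position $\rho(g)^nx_\Delta$ tends to $\hat i(a)$. The same holds for $b$.

Now let $a,b\in F\cap J$, and suppose $\hat i(a)$ and $\hat i(b)$ subtend an angle greater than $\delta$ at $O$. By Proposition~\ref{ladder}, $\LL(a,b)$ contains a uniformly tight path $\gamma$ with $\diam_O\gamma\ge\delta$. Lemma~\ref{basic}(3) gives
\[
d(O,\LL(a,b))\le t(O)+2\log(1/\delta)+C_1 .
\]
Every crossing line has an endpoint in the subarc of $J$ between $a$ and $b$, and so does some line of every ladder hexagon. So each point of $\LL(a,b)$ is a bounded distance from some $T_v$ for which $g_v$ has a fixed point in $J$. Since $\rho(g_v)$ moves the points of $T_v$ at most $L$, we get $\ell(J)\le2t(O)+4\log(1/\delta)+C_2$. Here $C_1$ and $C_2$ are uniform. Therefore
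\begin{equation}\label{est}
\diam_O\hat i(F\cap J)\le Ce^{-\ell(J)/4},
\end{equation}
with $C$ depending only on $S$ and $\epsilon$.

It remains to extend $\hat i$ continuously to $S^1$. Only finitely many elements move $O$ at most $R$. On each arc between consecutive fixed points of these elements, \eqref{est} bounds the oscillation of $\hat i$ by $Ce^{-R/4}$. So $\hat i$ has one-sided limits everywhere, and they agree except possibly at fixed points.

Consider a fixed point $g^+$. It is approached from either side by sequences $g^na$ with $a\in F$ not fixed by $g$, where we also use $g^{-1}$ if $g$ is parabolic. The point $\hat i(a)$ is not fixed by $\rho(g)$, so $\hat i(g^na)=\rho(g)^n\hat i(a)\to\rho(g)^+$. Hence both one-sided limits equal $\rho(g)^+$. Thus the \emph{CT}-map exists, and \eqref{est} gives the theorem.

Finally suppose that $S$ is a pair of pants. Then $\rho$ is conjugate to the inclusion and $\hat i$ is M\"obius. If $\diam_O\hat i(J)\ge\delta$, Lemma~\ref{zoom} gives a thick point $x$ at distance $t(O)+\tau(\delta)$ from $O$ with $\diam_x\hat i(J)\ge1$. Such points are a bounded distance from the invariant plane, so they range over a compact set modulo $G$. Hence $J$ contains a fixed point of an element moving $x$ a bounded distance, and the same estimate follows. \qed

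\section{H\"older parametrisations}\label{holder}

The \emph{$p$-variation} $V_p(c)$ of a path or loop $c$ is the supremum of $\sum(\diam c(J))^p$ over finite families of non-overlapping arcs $J$. We bound it in a form which will also serve for Theorem~\ref{D}.

\begin{prop}\label{variation}
Let $G$ be a Kleinian group for which $O$ is $\epsilon$-thick. Let $(G_j)$ be a family of subgroups which are Kleinian surface groups, for surfaces with $|\chi|\le\chi_0$, and let $c_j$ be their CT-maps. Suppose that any two non-commuting elements lie together in $G_j$ for at most two indices $j$. Then for $p>2$,
\[
\sum_jV_p(c_j)\le C(\chi_0,\epsilon,p).
\]
\end{prop}

\begin{proof}
Fix a finite family of non-overlapping closed arcs $J$ in the disjoint union of the parameter circles, and write $c(J)$ for their images. Let $n_\delta(x)$ be the number of them with $\diam_xc(J)\ge\delta$.

First let $x$ be thick for $G$, and hence for each $G_j$. Cut an arc counted by $n_\delta(x)$ into three subarcs whose images have visual diameter at least $\delta/3$. Apply Theorem~\ref{A} with $x$ as centre. Each open subarc contains a fixed point of a non-trivial element moving $x$ at most $R=R(\chi_0,\delta)$. Commuting elements have at most two fixed points between them, so two of these three elements do not commute. The number of pairs of elements of $G$ moving $x$ at most $R$ is bounded. Each non-commuting pair accounts for at most two indices $j$, and for at most two arcs in each circle. Thus $n_\delta(x)$ is bounded in terms of $\chi_0$ and $\delta$.

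Now let $x$ be arbitrary. By Lemma~\ref{zoom}, an arc counted by $n_1(x)$ is counted by $n_1(x')$ for some thick $x'$ on the sphere of radius $t(x)+\tau(1)$ about $x$. A maximal $1$-separated set of thick points on this sphere has $\prec e^{2t(x)}$ elements. The arc is counted by $n_{1/e}$ at one of them. Hence
\[
n_1(x)\prec e^{2t(x)}.
\]

For each $J$ choose $\xi,\eta\in c(J)$ realising its diameter, and let $x_J$ be the point of the geodesic $\xi\eta$ nearest to $O$. For $x\in B(x_J;1)$ we have $\diam_xc(J)\ge\pi/e>1$ and $\diam c(J)\prec1-|x|$. Integrating over these balls,
\[
\sum_J(\diam c(J))^p\prec\int_{\HHH^3}n_1(x)(1-|x|)^p\,d\vol\prec\int_{\HHH^3}e^{2t(x)}(1-|x|)^p\,d\vol .
\]
Lemma~\ref{A3} bounds the last integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We use the standard parametrisation by $p$-variation. Let $c\colon[0,1]\to\mathbb R^3$ be a non-constant loop with $V_p(c)<\infty$. The function $\omega_p(s)=V_p(c|_{[0,s]})/V_p(c)$ is continuous and non-decreasing \cite[Chapter 5]{FV}, and
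\begin{equation}\label{control}
|c(s)-c(s')|^p\le V_p(c)\,|\omega_p(s)-\omega_p(s')|.
\end{equation}
If $V_p(c)$ is finite for all $p>2$, put $p_k=2+1/k$ and $\omega=\sum_{k\ge1}2^{-k}\omega_{p_k}$. This is a monotone map of the circle which collapses exactly the arcs where $c$ is constant. By \eqref{control}, $c=c'\circ\omega$, where $c'$ is constant on no arc and is $1/p_k$-H\"older with a constant depending only on $k$ and an upper bound for $V_{p_k}(c)$.

Apply this to $c=\hat i$. Proposition~\ref{variation}, for the family consisting of $G$ alone, bounds every $V_{p_k}(\hat i)$. Since $\hat i$ is constant on no arc, $\omega$ is a homeomorphism, and we take $\phi=\omega^{-1}$.
\end{proof}

\section{Geometric limits}\label{limits}

\begin{proof}[Proof of Theorem~\ref{C}]
There is $\epsilon>0$ such that $O$ is $\epsilon$-thick for every $G_n$. Otherwise, taking powers of elements with small displacement, we would find elements of $H$ with every positive displacement at $O$, contradicting discreteness. It follows that for $h\in H$, a sequence $h_n\in\G$ with $\rho_n(h_n)\to h$ is unique for large $n$. In particular $(hh')_n=h_nh'_n$ for large $n$.

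By Theorem~\ref{B} and the Arzel\`a-Ascoli theorem, there are homeomorphisms $\phi'_n$ such that a subsequence of $\hat i_n\circ\phi'_n$ converges uniformly to a loop $c$. This loop has finite $p$-variation for all $p>2$. Its image contains the fixed points of $H$, as these are limits of fixed points of the $G_n$. So it contains $\Lambda_H$, and $c$ is not constant.

As in the previous proof, write $c=\hat i_H\circ\omega$, with $\hat i_H$ constant on no arc and satisfying (3). The monotone map $\omega$ is a uniform limit of homeomorphisms $\omega_n$. Put $\phi_n=\phi'_n\omega_n^{-1}$. Then $c_n=\hat i_n\circ\phi_n$ converges uniformly to $\hat i_H$, which is (1).

To see that the image is exactly $\Lambda_H$, let $J$ be any open arc. The diameters of $c_n(J)$ are bounded below. By Theorem~\ref{A}, $c_n(J)$ contains a fixed point of an element of $G_n$ whose displacement at $O$ is at least $\epsilon$ and bounded independently of $n$. These elements subconverge to a non-trivial element of $H$ with a fixed point in $\hat i_H(\overline J)$. Thus $\Lambda_H$ is dense in the image, and so equal to it.

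For $h\in H$ put $f_n=\phi_n^{-1}h_n\phi_n$, so that
\begin{equation}\label{equiv}
c_n\circ f_n=\rho_n(h_n)\circ c_n .
\end{equation}
The $f_n$ are equicontinuous. If not, then along a subsequence there are arcs $J_n$ with lengths tending to zero such that $f_n(J_n)$ contains a fixed arc $J$. By \eqref{equiv}, $\diam c_n(J)\to0$. So $\hat i_H$ is constant on $J$, a contradiction.

Since $H$ is countable, we may pass to a subsequence along which $f_n$ converges uniformly to a map $\theta(h)$, for every $h$. Then $\theta(hh')=\theta(h)\theta(h')$ and $\theta(1)$ is the identity. So $\theta$ is an action by homeomorphisms satisfying (2). Letting $n\to\infty$ in \eqref{equiv} gives $\hat i_H\circ\theta(h)=h\circ\hat i_H$. If $\theta(h)$ is the identity then $h$ fixes $\Lambda_H$ pointwise, so $h=1$.
\end{proof}

\section{Connected limit sets}\label{connected}

To prove Theorem~\ref{D} we first cover the limit set by few small continua, and then run a curve through them.

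\begin{prop}\label{cover}
Let $G$ be as in Theorem~\ref{D} and let $p>2$. For each $r\le1$, the set $\Lambda_G$ is a union of at most $C(k,\epsilon,p)r^{-p}$ continua of diameter at most $r$.
\end{prop}

\begin{proof}
The components $\Omega_j$ of $\Chat\setminus\Lambda_G$ are simply connected. Let $G_j$ be their stabilisers. By the Ahlfors finiteness theorem and the Bers area inequality, $\Omega_j/G_j$ has area at most $4\pi(k-1)$. Its punctures correspond to parabolics, and $\Lambda_{G_j}=\partial\Omega_j$ (see \cite{Mar}). So $G_j$ is a Kleinian surface group whose \emph{CT}-map $c_j$ parametrises $\partial\Omega_j$.

Two non-commuting elements cannot both preserve each of three components. Indeed the group they generate has three distinct loxodromic fixed points, each accessible from every invariant component along an invariant path. Three invariant components would therefore embed the graph $K_{3,3}$ in the sphere. Hence Proposition~\ref{variation} gives $\sum_jV_p(c_j)\prec1$.

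Call $\partial\Omega_j$ \emph{large} if its diameter is at least $r/4$. Only finitely many are large. Let $B\subset B'$ be concentric closed discs on the sphere of Euclidean radii $r/4$ and $r/2$. Suppose $B$ meets $\Lambda_G$, and fix $z_0\in\Lambda_G\cap B$.

Given $z\in\Lambda_G\cap B$, follow the great circle in $B$ from $z$ towards $z_0$ until it first reaches a large boundary or $z_0$. Call this arc $E$. If $\Omega_j$ meets $E$, then $\partial\Omega_j$ meets $E$ and is not large, so it lies in $B'$. The union of $E\cap\Lambda_G$ and these connected sets $\partial\Omega_j$ has connected closure. For a partition of the closure into two closed sets would give one of $E$, on assigning $E\cap\Omega_j$ to the part containing $\partial\Omega_j$.

It follows that every component of $\Lambda_G\cap B'$ which meets $B$ contains either $z_0$ or a point of $B$ on a large boundary. In the second case it contains a set $c_j(J)$ of diameter $r/4$, for some arc $J$. Different components give disjoint arcs.

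Now cover the sphere by $\prec r^{-2}$ discs $B$, divided into boundedly many families within which the discs $B'$ are disjoint. The components just considered cover $\Lambda_G$, and their number is $\prec r^{-2}+r^{-p}\sum_jV_p(c_j)\prec r^{-p}$.
\end{proof}

Theorem~\ref{D} follows from Proposition~\ref{cover} and the next lemma, with $2<p<q=1/\alpha$. For general metric continua, a parametrisation with any exponent below $1/(2p)$ is given in \cite{BMNS}.

\begin{lemma}
Let $q>p\ge1$. Let $\Lambda$ be a continuum in the unit sphere which, for each $r\le1$, is a union of at most $Ar^{-p}$ continua of diameter at most $r$. Then $\Lambda$ is the image of a $1/q$-H\"older loop with constant depending only on $A,p,q$.
\end{lemma}

\begin{proof}
Put $r_n=12000^{-n}$ and let $\CC_n$ be such a cover for $r_n$. Fix $m$, and call a subset of $\CC_m$ a \emph{cluster} if its union is connected. We construct successively coarser partitions $\Pi_m,\dots,\Pi_0$ of $\CC_m$ into clusters, such that $\Pi_n$ has at most $\#\CC_n$ members, each of diameter at most $r_{n-1}$. Let $\Pi_m$ consist of singletons.

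Suppose $\Pi_{n+1}$ is given. For $Q\in\CC_n$, let $Q^+$ be the union of its clusters which meet $Q$. Choose a cube of the grid $r_n\mathbb Z^3$ meeting $Q$, and colour $Q$ by the coordinates of that cube modulo $10$. There are $1000$ colours. Each $Q^+$ is connected and lies within $2r_n$ of its cube. So each component $E$ of the union of the $Q^+$ of one colour has diameter at most $6r_n$.

Treat the colours in turn. If no cluster of $E$ has yet been used, let $E$ start a new member of $\Pi_n$. Otherwise take its unused clusters one at a time, always choosing one which meets a used cluster of $E$, and add it to the member containing that cluster. Each colour increases diameters by at most $12r_n$. So $\Pi_n$ has the required properties.

Choose a spanning tree in the intersection graph of $\CC_m$ which restricts to a tree on every cluster of every $\Pi_n$. Represent each vertex by a point of its continuum and each edge by a straight segment. Let $\gamma_m$ be a loop which traverses each edge twice. Its length is $\prec r_m^{1-p}$, so in a non-overlapping family the arcs of diameter at most $3r_{m-1}$ contribute $\prec r_m^{q-p}$ to $V_q(\gamma_m)$.

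For $n\le m$, the midpoints of the edges between clusters of $\Pi_n$ cut $\gamma_m$ into at most $2Ar_n^{-p}$ arcs of diameter at most $3r_{n-1}$. So at most $2Ar_n^{-p}$ non-overlapping arcs have greater diameter. Summing over scales gives $V_q(\gamma_m)\prec\sum_nr_n^{q-p}\prec1$. Reparametrise the $\gamma_m$ using \eqref{control}. A subsequence converges to a $1/q$-H\"older loop with image $\Lambda$.
\end{proof}

\section*{Appendix: Estimates for tubes}

The first two lemmas are variants of the estimates for horoballs and tubes in the appendix of \cite{MS1}.

\begin{applemma}\label{A1}
Let $\Theta$ be a tube.
\begin{enumerate}
\item Suppose a loxodromic or parabolic $g$ preserves $\Theta$ and moves its points at most $L$. If $x\in\Theta$ has depth $t$, then $\sinh(d(x,gx)/2)\le2e^{-t}\sinh(L/2)$.
\item Points of $\partial\Theta$ at distance $D$ are joined on $\partial\Theta$ by a path of length at most $\pi\sinh(D/2)$.
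\end{enumerate}
\end{applemma}

\begin{proof}
Take two points at distance $r$ from the axis, differing by a translation $u$ and a rotation $\vartheta\in[-\pi,\pi]$. Their distance $D$ satisfies
\[
\sinh^2(D/2)=\sinh^2(u/2)\cosh^2r+\sin^2(\vartheta/2)\sinh^2r .
\]
Replacing $r$ by $r-t$ multiplies both $\cosh r$ and $\sinh r$ by at most $2e^{-t}$, which gives (1). The distance between the points along the cylinder is $(u^2\cosh^2r+\vartheta^2\sinh^2r)^{1/2}$, which gives (2). For horoballs, the distance along a horosphere is $2\sinh(D/2)$, and it contracts by $e^{-t}$ at depth $t$.
\end{proof}

In the ball model every tube has the form
\[
\Theta=\{x:\psi(x)\le\kappa\},\qquad\psi(x)=\frac{|x-\xi|\,|x-\eta|}{1-|x|^2},
\]
where $\xi,\eta$ are the ends of its axis, and $\xi=\eta$ for a horoball. Indeed $\psi$ is proportional to the hyperbolic cosine of the distance to the axis, or is the exponential of a Busemann function. Moving a distance $t$ directly away from the axis, or from $\xi$ in the case of a horoball, multiplies $\psi$ by a factor between $e^t/2$ and $e^t$. As $\psi(O)=1$, we have $\kappa\le e^t$ if $O$ has depth at most $t$.

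\begin{applemma}\label{A2}
If $x$ has depth at most $t$ in a tube $\Theta$, then every connected subset $E$ of $\Theta$ at distance at least $t+T$ from $x$ has $\diam_xE\le4\pi e^{-T/2}$.
\end{applemma}

\begin{proof}
Take $x=O$. For $y\in E$ we have $1-|y|^2\le4e^{-t-T}$, and so $|y-\xi||y-\eta|\le4e^{-T}$. Thus $E$ lies in the union of the Euclidean balls of radius $s=2e^{-T/2}$ about $\xi$ and $\eta$. We may assume $s<1$, and then each ball subtends an angle at most $\pi s$.
\end{proof}

\begin{applemma}\label{A3}
If $O$ is $\epsilon$-thick for a Kleinian group and $p>2$, then
\[
\int_{\HHH^3}e^{2t(x)}(1-|x|)^p\,d\vol\le C(\epsilon,p).
\]
\end{applemma}

\begin{proof}
Since $d\vol=8(1-|x|^2)^{-3}dx$, the integral of $(1-|x|)^p$ over $\HHH^3$ is finite. This deals with the thick part.

Let $\Theta=\{\psi\le\kappa\}$ be the closure of a thin component. On $\Theta$ we have $e^{t(x)}\le2\kappa/\psi(x)$. Also $1-|x|$ is at most $|x-\xi|$ and at most $|x-\eta|$, so $\Theta$ lies within Euclidean distance $2\kappa$ of both $\xi$ and $\eta$. The integral over $\Theta$ is therefore
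\[
\prec\kappa^2\int_\Theta\frac{(1-|x|)^{p-1}}{|x-\xi|^2|x-\eta|^2}\,dx\prec\kappa^2\int_\Theta\bigl(|x-\xi|^{p-5}+|x-\eta|^{p-5}\bigr)dx\prec\kappa^p .
\]

At most one thin component contains $O$, and for it $\kappa\le e^{t(O)}\prec1$. For any other, let $y_\Theta$ be the point of $\Theta$ nearest to $O$. Then $\kappa\le2e^{-d(O,y_\Theta)}\prec1-|y_\Theta|$. The point $y_\Theta$ is thick and is moved $\epsilon_0$ by an element preserving $\Theta$. These elements are different for different components, so a unit ball contains boundedly many of the $y_\Theta$. The sum of $\kappa^p$ over these components is thus $\prec\int(1-|x|)^p\,d\vol$.
\end{proof}

\end{document}
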